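# Comparison-free Witnesses for the Growth of Distance Automata

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines how fast a distance automaton, that is, a min-plus automaton with weights in $\mathbb N$, can grow. Its largest value on words of length at most $n$ is either bounded or $\Theta(n^\alpha)$ for a rational $\alpha\in(0,1]$. The exponent is computable, and every rational in this interval occurs.

These results come from a normal form. Up to a constant factor in the values of finitely many min-plus and max-plus automata, any word can be replaced by one built with boundedly many concatenations and powers. The construction iterates substitutions of words for letters, and extremal inputs can be generated by comparison-free polyregular functions.

We also describe the joint orders of magnitude of several automata by computable polyhedral cones. This decides big-O comparisons that mix min-plus and max-plus automata.

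## 1 Introduction

A finite automaton with weights in $\mathbb N$ gives each run a total weight. Keeping the lightest accepting run on each word defines a *min-plus* or *distance* automaton, and keeping the heaviest defines a *max-plus* automaton. Exact comparison of these functions is undecidable [10], so much of their theory concerns orders of magnitude. Three lines of work lead to our question.

- *Boundedness.* Hashiguchi [6] proved that one can decide whether a distance automaton is bounded on its domain. Unboundedness is always witnessed by a word expression with nested powers [7, 11, 15].
- *Comparison up to a constant factor.* Whether $1+f=O(1+g)$ is decidable when both functions are min-plus (Colcombet and Daviaud [3]), and when both are max-plus (Daviaud and Purser [5]).
- *Growth exponents.* Let $G_f(n)$ be the largest value of $f$ on accepted words of length at most $n$.
  - For distance automata, Simon [14] showed that $G_f(n)=\Theta(n^{1/p})$ occurs for every integer $p\ge1$. The witnesses above give $G_f(n)=\Omega(n^{1/p})$ for some $p$ whenever $f$ is unbounded. The method of [3] approximates the coefficient of linear growth, but does not distinguish sublinear rates.
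  - For max-plus automata, Colcombet, Daviaud and Zuleger [4] solved the dual problem. The maximal length of a word of value at most $n$, when finite, is $\Theta(n^\alpha)$ for a computable rational $\alpha$.

**The growth problem.** Simon's results leave three questions about distance automata. Is the growth always a power of $n$? Can it be computed? Which rates occur? To our knowledge these questions have remained open. We answer all three:

- $G_f$ is bounded or is $\Theta(n^\alpha)$ with $\alpha\in\mathbb Q\cap(0,1]$, so no logarithmic factor ever appears (§5);
- the case that holds, and the exponent $\alpha$, can be computed (§5);
- every rational in $(0,1]$ is attained, and not only the numbers $1/p$ (§6).

**Further properties.** We in fact describe the joint behaviour of any finite family of min-plus and max-plus automata (Theorem 5.1). The rationality theorem of [4] and the decidability of the two big-O problems above are special cases, although we do not recover their complexity bounds. Mixed comparisons become decidable too, as do comparisons involving products.

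**Related techniques.** Nguyễn, Noûs and Pradic [12] generate the comparison-free polyregular functions by *composition by substitution*. One writes a word of placeholders, then replaces each placeholder by a word that does not depend on where it stands. They show that the nesting depth of this operation determines the growth of the output, and that on unary inputs it produces nested powers.

We make similar substitutions in the *inputs* of an automaton, and use their functions to describe extremal inputs (§3). Different parts of a word may use unboundedly many unrelated scales. We show that a bounded nest of substitutions reproduces their total effect (§4).

Nested powers as witnesses go back to [7], and the closest precedent for optimizing their exponents is [4]. Our max-plus step (§A.5) uses factorization forests in the same spirit as that paper. The new ingredient is the induction for min-plus automata, which removes one state at a time by restricting to a band of distances. Slicing by distance is familiar from graph decompositions such as [9].

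## 2 Preliminaries

**Notations.** We write $[d]=\{1,\dots,d\}$. Two numbers $x,y\ge0$ are *within a factor* $C$ if $x\le Cy$ and $y\le Cx$. Matrix inequalities are entrywise, and $A\wedge N$ is the matrix $A$ with every entry truncated at $N$. The *support* of a min-plus or max-plus matrix is the Boolean matrix of its finite entries. Taking supports is a monoid morphism.

Let $\mu$ be a morphism from words to min-plus matrices indexed by $Q$. A *path* on $a_1\dots a_K$ is a sequence $q_0,\dots,q_K\in Q$, and $q_j$ is its state at *time* $j$. Its *cost* is $\sum_j\mu(a_j)[q_{j-1},q_j]$. Thus $\mu(w)[p,q]$ is the least cost of a path on $w$ from $p$ to $q$.

### 2.1 Tropical automata

**Definition 2.1.** A *tropical automaton* is a nondeterministic finite automaton whose transitions carry weights in $\mathbb N$. Its *domain* is the language it accepts. On this domain it defines a *min-plus function* and a *max-plus function*, namely the least and the greatest weight of an accepting run. We call both *tropical functions*.

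If some run on $w$ leads from $p$ to $q$, we write $\min_w(p,q)$ and $\max_w(p,q)$ for the extreme weights of such runs. Note that $w\mapsto|w|$ is a tropical function.

**Example 2.2.** The function $g(a^{n_1}b\cdots b\,a^{n_k})=\min(k-1,n_1,\dots,n_k)$ is min-plus: a run either pays for all the $b$'s or pays for one block of $a$'s. Its growth is $\Theta(n^{1/2})$.

**Example 2.3.** With the same $g$, let
$$f(u_1\#\cdots\#u_k)=\min\Big(|u_1|,\dots,|u_k|,\ \sum_i g(u_i)\Big).$$
For $u=(a^nb)^na^n$, the word $(u\#)^nu$ has length $\Theta(n^3)$ and value $\Theta(n^2)$. We will see in §6 that this is optimal, so $G_f(n)=\Theta(n^{2/3})$.

### 2.2 Cycles and factorizations

We need two classical tools.

**Lemma 2.4.** *In a directed multigraph with $d$ vertices, the edges of any walk can be partitioned into simple cycles and a* skeleton*. The skeleton is a walk of length at most $d^2$ with the same endpoints and the same visited vertices.*

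*Proof.* Cut the walk at the first visit to each vertex. In each of the at most $d$ pieces, remove simple cycles until no vertex repeats. ∎

**Theorem 2.5** (Simon [13]). *Let $\beta$ be a morphism from words to a finite monoid with $m$ elements. Every nonempty word has a factorization tree of height at most $9m$ whose leaves are letters, and in which each inner node has either two children or children that $\beta$ all maps to one idempotent.*

## 3 Composition by substitution

**Definition 3.1** ([12, §4]). Given $f:\Gamma^*\to I^*$ and $g_i:\Gamma^*\to\Sigma^*$ for $i\in I$, their *composition by substitution* sends $w$ to $g_{i_1}(w)\cdots g_{i_k}(w)$, where $f(w)=i_1\cdots i_k$. The *comparison-free polyregular* (cfp) functions form the closure of the regular string functions under this operation.

All occurrences of a placeholder $i$ receive the same word. Consequently a short description of the outer word, together with short descriptions of the substituted words, gives a short description of the result. We measure descriptions as follows.

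**Definition 3.2.** A *pattern* is a finite sequence of items. An item is a letter or a power $(e)^x$, where $e$ is a pattern and $x$ is a variable used nowhere else. The *size* of a pattern counts its letter occurrences and its variables. An *instance* is obtained by giving the variables positive integer values. We write $\|w\|$ for the least size of a pattern of which $w$ is an instance.

Over a finite alphabet there are finitely many patterns of each size, up to renaming of variables.

**Lemma 3.3.** *If $h$ is a morphism and $\|h(i)\|\le s$ for every letter $i$, with $s\ge1$, then $\|h(y)\|\le s\,\|y\|$.*

*Proof.* In a pattern for $y$, replace each occurrence of $i$ by a fresh copy of a pattern for $h(i)$. ∎

**Proposition 3.4.** *Replace each variable of a pattern by a polynomial in $n$ with coefficients in $\mathbb N$. The resulting sequence of words, viewed as a function of $a^n$, is cfp.*

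*Proof.* Cfp functions are closed under concatenation [12, Proposition 4.8]. Sums and products of unary words are concatenations and compositions by substitution, so $a^n\mapsto a^{p(n)}$ is cfp for $p\in\mathbb N[n]$. Composing it by substitution with a sequence $u(n)$ gives $u(n)^{p(n)}$. Conclude by induction on the pattern. ∎

These are the *poly-pumping sequences* of [12, §9].

## 4 A comparison-free normal form

Our main technical result says that patterns of bounded size exhibit every behaviour of a tropical automaton.

**Theorem 4.1.** *From a tropical automaton one can compute $s$ and $C$ such that every word $w$ admits a word $v$ with $\|v\|\le s$ and the following properties, for all states $p,q$:*

- *there is a run from $p$ to $q$ on $v$ if and only if there is one on $w$;*
- *in that case $\min_v(p,q)$ and $\min_w(p,q)$ are within a factor $C$, and so are $\max_v(p,q)$ and $\max_w(p,q)$.*

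The difficult inequality is $\min_v\ge\min_w/C$, since rearranging a word must not create any cheap run.

**Ingredients of the proof.** The induction will treat whole factors as letters, so we allow arbitrary alphabets and real weights. It also needs paths that may start or stop in the middle of a word.

**Definition 4.2.** A *network of width* $d$ is a morphism $\mu$ from words to min-plus matrices with entries in $[0,\infty]$. The matrices are indexed by $d$ *inner* states and possibly by one or both of the *terminals* $\mathsf{in}$ and $\mathsf{out}$. For every letter $a$ we require that:

- $\mu(a)[\mathsf{in},\mathsf{in}]=0$, and $\mu(a)[q,\mathsf{in}]=\infty$ for $q\ne\mathsf{in}$;
- $\mu(a)[\mathsf{out},\mathsf{out}]=0$, and $\mu(a)[\mathsf{out},q]=\infty$ for $q\ne\mathsf{out}$.

The *level* of $\mu$ is $3d$ plus its number of terminals. A network with no terminal is *plain*.

A path of finite cost between other states never visits a given terminal. Deleting a terminal therefore gives a network of lower level with the same remaining entries.

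**Definition 4.3.** A *system* consists of a morphism $\varphi$ to a finite monoid, finitely many *counters* (morphisms to $(\mathbb R_{\ge0},+)$), and finitely many networks. A word $v$ *$C$-imitates* $w$ for this system if:

1. every letter of $v$ occurs in $w$;
2. $\varphi(v)=\varphi(w)$;
3. $\ell(w)\le\ell(v)\le C\ell(w)$ for every counter $\ell$;
4. $\mu(v)\ge\mu(w)/C$ for every network $\mu$.

To *add* a finite-monoid morphism to a system means to pair it with $\varphi$.

**Theorem 4.4.** *From bounds on the size of the monoid, the number of counters, and the number and widths of the networks, one can compute $s$ and $C$ with the following property. For every system within these bounds, every word is $C$-imitated by a word $v$ with $\|v\|\le s$.*

Each step of the induction is a substitution of words for letters, justified by the next lemma. For a system $\mathcal S$ and a morphism $h$, let $\mathcal Sh$ be the system obtained by precomposing everything with $h$. It satisfies the same bounds.

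**Lemma 4.5.** *Let $w=u_1\cdots u_L$, and define morphisms on $[L]^*$ by $h(i)=u_i$ and $h'(i)=u_i'$. Suppose that each $u_i'$ $C'$-imitates $u_i$ for $\mathcal S$, and that $y$ $C$-imitates the word $1\,2\cdots L$ for $\mathcal Sh$. Then $h'(y)$ $CC'$-imitates $w$ for $\mathcal S$.*

*Proof.* Each of the four conditions survives the concatenation of any number of words, with the same constant. So $h'(y)$ $C'$-imitates $h(y)$, which $C$-imitates $w$. ∎

Taking single letters as the $u_i$ shows that we may assume the letters of $w$ to be pairwise distinct. We can then attach to each letter any information about its position.

The tool that lowers the width is the following. A *potential* for $\mu$ on $w=a_1\cdots a_K$ is a family of numbers $D_j(q)\in[0,\infty]$, for $0\le j\le K$, such that
$$D_j(q)\le D_{j-1}(p)+\mu(a_j)[p,q]\qquad\text{for all } j\ge1,\ p,\ q.$$
Fix a *band* $(t,t')$ with $0\le t<t'<\infty$. At time $j$, a state $q$ is *low* if $D_j(q)\le t$, *high* if $D_j(q)\ge t'$, and *middle* otherwise.

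**Lemma 4.6** (band lemma). *Let $\mu$ have state set $Q$, and let the letters of $w=a_1\cdots a_K$ be distinct, with $K\ge1$. Suppose that at most $d'$ states are middle at each time. Then there are a network $\nu$ of width $d'$ and a morphism $\kappa$ to a monoid with at most $9^{|Q|}+2$ elements with the following property. If $v$ $C$-imitates $w$ for $\kappa$ and $\nu$, then*
$$\mu(v)[p,q]\ge(t'-t)/C$$
*whenever $p$ is low at time $0$ and $q$ is high at time $K$.*

For a network of width $d$, call a time *full* if all $d$ inner states are middle. If the terminals are never middle and no time is full, the lemma replaces a lower bound in width $d$ by one in width $d-1$. Full times are handled in two ways:

- in a plain network, we slice the cost of the cheapest path into bands that are never full, and add up their widths with a counter;
- in a network with terminals, a stretch of full times makes one terminal too expensive to use, so we can delete it there.

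Appendix A gives the complete proofs.

## 5 Patterns vs asymptotic growth

The values of an automaton on a fixed pattern are governed by monomials in the exponents. On a logarithmic scale, Theorem 4.1 therefore reduces growth questions to linear programming.

Let $f_1,\dots,f_k$ be tropical functions whose common domain $\mathcal D$ is nonempty. Their *profile* is the set of vectors
$$\lambda(w)=\big(\log(1+f_1(w)),\dots,\log(1+f_k(w))\big),\qquad w\in\mathcal D.$$
A *rational cone* is the set of non-negative combinations of finitely many rational vectors.

**Theorem 5.1.** *One can compute a finite union $\mathcal K\subseteq\mathbb R_{\ge0}^k$ of rational cones at finite Hausdorff distance from the profile. For every rational point $y\in\mathcal K$, there are an integer $m\ge1$ and a cfp sequence $(w_n)$ in $\mathcal D$ such that $1+f_i(w_n)=\Theta(n^{my_i})$ for all $i$.*

The case of two functions gives their optimal trade-off.

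**Theorem 5.2.** *Let $f,g$ be tropical functions with nonempty common domain $\mathcal D$, and let*
$$R(n)=\sup\{1+f(w)\mid w\in\mathcal D,\ g(w)\le n\}.$$
*Either $R(n)=\infty$ for all large $n$, or $R(n)=\Theta(n^\alpha)$ for a rational $\alpha\ge0$. One can decide which case holds and compute $\alpha$. If $\alpha>0$, some cfp sequence $(w_n)$ satisfies $g(w_n)\to\infty$ and $f(w_n)=\Theta(g(w_n)^\alpha)$.*

Take $g(w)=|w|$. Since $f(w)=O(|w|)$, we obtain the announced result.

**Corollary 5.3.** *For a distance automaton computing $f$, either $G_f$ is bounded or $G_f(n)=\Theta(n^\alpha)$ for a rational $\alpha\in(0,1]$. The case and the exponent are computable.*

This applies to the quantity studied in [14], the least number of nondeterministic steps with which a given automaton accepts a word. It also applies to the least number of factors from a regular language $L$ needed to write a word of $L^*$.

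**Corollary 5.4.** *Let $U,V$ be terms built from $1+f_1,\dots,1+f_k$ using $+$, $\times$, $\min$ and $\max$, where each $f_i$ is min-plus or max-plus. It is decidable whether $U=O(V)$ on $\mathcal D$.*

## 6 Separation results

Corollary 5.3 is the only restriction on the exponent. In particular, there are infinitely many growth rates between any two consecutive rates $n^{1/(p+1)}$ and $n^{1/p}$ of Simon's examples.

**Theorem 6.1.** *For every rational $\alpha\in(0,1]$, some total min-plus function $f$ satisfies $G_f(n)=\Theta(n^\alpha)$.*

*Proof idea.* The constructions of Examples 2.2 and 2.3 can be applied to any total min-plus function. They act on $1/\alpha-1$ by the two maps that generate the Calkin–Wilf tree of positive rationals [1]. The details are in Appendix C. ∎

## 7 Further topics

**Complexity.** Deciding boundedness is already PSPACE-complete (see [8]). Our bound on pattern size comes from a nested recursion, and we claim only that it is computable.

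**Problem 7.1.** What is the complexity of computing the exponent in Corollary 5.3?

**Counters with resets.** The theory of regular cost functions [2] compares richer automata up to arbitrary correction functions. We do not know whether Theorem 5.2 holds for them.

**Trees.** Rationality fails for min-plus tree automata. On ternary trees, give each leaf the value $1$ and each inner node the sum of the two smallest values of its children. Complete trees with $n$ leaves have value $n^{\log_3 2}$. No tree does better, by induction using $(x+y)^\gamma\le x^\gamma+2y^\gamma$ for $0\le x\le y$ and $\gamma=\log_23$.

## A Proofs for §4 (the normal form)

Throughout this appendix, $w=a_1\cdots a_K$ is nonempty and has distinct letters. The empty word imitates itself.

Suppose that each time $j$ has a colour $\chi_j$ in a finite set $Z$. Make $Z^2\cup\{0,1\}$ a monoid with zero $0$ and identity $1$, where $(x,y)(y',z)$ is $(x,z)$ if $y=y'$ and $0$ otherwise. The *gluing morphism* of the colouring is $\kappa(a_j)=(\chi_{j-1},\chi_j)$. If $\kappa(v)=\kappa(w)$, then consecutive letters of $v$ agree on the colour between them, and $v$ starts with colour $\chi_0$ and ends with colour $\chi_K$.

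### A.1 Proof of Lemma 4.6

Colour each time by the map $Q\to\{\text{low},\text{middle},\text{high}\}$ that it defines, and let $\kappa$ be the gluing morphism. Fix an order on $Q$. At each time:

- $\mathsf{in}$ *represents* the low states;
- $\mathsf{out}$ represents the high states;
- $i\in[d']$ represents the $i$-th middle state, if there is one.

For $x\ne\mathsf{out}$ and $y\ne\mathsf{in}$, let $\nu(a_j)[x,y]$ be the minimum of $\mu(a_j)[p,q]$ over the $p$ represented by $x$ at time $j-1$ and the $q$ represented by $y$ at time $j$. An empty minimum is $\infty$. The remaining entries are prescribed by Definition 4.2.

A $\nu$-path of finite cost on $w$ from $\mathsf{in}$ to $\mathsf{out}$ has the same cost as a $\mu$-path, on some factor of $w$, from a low state to a high state. Summing the potential inequalities along the latter gives $\nu(w)[\mathsf{in},\mathsf{out}]\ge t'-t$.

Now let $v$ $C$-imitate $w$ for $\kappa$ and $\nu$. Every time in $v$ has a well-defined colour. Take a $\mu$-path on $v$ from $p$ to $q$. It starts low and ends high. Consider the first time at which it is high, and the last earlier time at which it is low. In between it is middle, so this portion gives a $\nu$-path on $v$ from $\mathsf{in}$ to $\mathsf{out}$ of no greater cost. Hence
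$$\mu(v)[p,q]\ge\nu(v)[\mathsf{in},\mathsf{out}]\ge(t'-t)/C.\qquad∎$$

### A.2 Proof of Theorem 4.4: the induction and its base

Let $H(n,k)$ be the theorem restricted to systems whose networks have level at most $n$, with at most $k$ of level exactly $n$. We first prove the theorem for levels at most $2$, that is, for width $0$. For $n\ge3$, the statement $H(n,0)$ follows from the statements $H(n-1,k)$. Sections A.3 and A.4 prove $H(n,k)\Rightarrow H(n,k+1)$.

Every use of an induction hypothesis will concern a system whose bounds are computable from the original ones. The argument thus gives a terminating recursion for $s$ and $C$. We call a quantity *bounded* when it has such a computable bound.

A network of width $0$ has at most one non-constant entry. This is $\mu(w)[\mathsf{in},\mathsf{out}]$, the minimum of $\mu(a)[\mathsf{in},\mathsf{out}]$ over the letters $a$ of $w$. For these networks, condition 4 of imitation follows from condition 1.

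It remains to treat a monoid with $m$ elements and $r$ counters. Write $V(u)\in\mathbb R_{\ge0}^r$ for the vector of counter values. The word $w$ labels a walk from $1$ to $\varphi(w)$ in the right Cayley graph of the monoid. Split this walk by Lemma 2.4.

By Carathéodory's theorem for cones, the sum of the vectors of the removed cycles equals $\sum_i\theta_iV(\gamma_i)$, for at most $r$ of these cycles $\gamma_i$ and reals $\theta_i>0$. Insert $\lceil\theta_i\rceil$ consecutive copies of $\gamma_i$ into the skeleton, at a visit to the base vertex of $\gamma_i$. The label $v$ of the resulting walk uses only letters of $w$, and satisfies
$$\varphi(v)=\varphi(w),\qquad \|v\|\le m^2+r(m+1),\qquad V(w)\le V(v)\le(r+1)V(w).$$
The last inequality holds because $V(\gamma_i)\le V(w)$ for each $i$.

### A.3 Removing a plain network

Let $n=3d$ with $d\ge1$, and assume $H(n,k)$. Consider a system made of a plain network $\mu$ of width $d$ and a system $\mathcal S$ covered by $H(n,k)$.

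Write $c(u)$ for the least entry of $\mu(u)$, and set $c=c(w)$. We have $c(uu')\ge c(u)+c(u')$. Add the support of $\mu$ to $\mathcal S$, so that infinite entries are preserved. If $c=\infty$, we are done by $H(n,k)$. Assume that $c<\infty$.

**Entries much larger than $c$.** Let $N=\mu(w)[p,q]$ be finite and positive, with $N\ge3c$. Use the potential $D_j(r)=\mu(a_1\cdots a_j)[p,r]$. Its minimum over $r$ is non-decreasing in $j$.

We claim that one of the bands $(0,N/3)$ and $(2N/3,N)$ is never full. Suppose instead that the first is full at time $i$ and the second at time $j$. Then $i<j$, and every path on $w$ costs more than $N/3\ge c$ between these times. This contradicts the definition of $c$.

For either band, $p$ is low at time $0$ and $q$ is high at time $K$. Apply Lemma 4.6 with $d'=d-1$ to a band that is never full, and add the resulting $\nu$ and $\kappa$ to $\mathcal S$. Do this for each such entry, and call the resulting system $\mathcal S_1$. The new networks have level $3d-1$, so $H(n,k)$ still covers $\mathcal S_1$. Any word $v$ that $C$-imitates $w$ for $\mathcal S_1$ satisfies $\mu(v)[p,q]\ge N/(3C)$ for all these entries.

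If $c=0$, this finishes the proof. Otherwise the remaining positive finite entries are below $3c$. It therefore suffices to imitate $w$ for $\mathcal S_1$ while keeping $c(v)$ above a bounded fraction of $c$.

**Slicing the least entry.** Now use the potential
$$D_j(q)=\min\Big(c,\ \min_p\mu(a_1\cdots a_j)[p,q]\Big).$$
Let $m_j$ and $M_j$ be its minimum and maximum over $q$. The sequence $(m_j)$ is non-decreasing, $m_0=M_0=0$, and $m_K=M_K=c$.

Set $j_0=0$ and $t_0=0$. As long as $t_i<c$, choose $j_{i+1}$ to minimize $M_j$ among the times $j$ with $m_j>t_i$, and set $t_{i+1}=M_{j_{i+1}}$. Such times exist, since $K$ is one. We have
$$t_{i+1}\ge m_{j_{i+1}}>t_i=M_{j_i}\ge m_{j_i},$$
so both $(t_i)$ and $(j_i)$ increase strictly. The process ends with $t_r=c$ for some $r$. Put $j_{r+1}=K$.

For $0\le i<r$, let $W_i$ be the factor of $w$ between times $j_i$ and $j_{i+2}$. The band $(t_i,t_{i+1})$ has three properties:

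- it is never full, because $m_j>t_i$ implies $M_j\ge t_{i+1}$;
- all states are low at the start of $W_i$, because $M_{j_i}=t_i$;
- all states are high at the end of $W_i$, because $m_{j_{i+2}}\ge t_{i+1}$.

Apply Lemma 4.6 to $W_i$ with $d'=d-1$. Then apply $H(n,k)$ to $\mathcal S_1$ extended by the resulting $\nu$ and $\kappa$. For a bounded $C_1$ independent of $i$, we obtain a word $W_i'$ of bounded size that $C_1$-imitates $W_i$ for $\mathcal S_1$ and satisfies
$$c(W_i')\ge(t_{i+1}-t_i)/C_1.$$

**Substitution.** The factors $W_i$ with $i$ of a fixed parity are disjoint. Choose a parity for which the widths $t_{i+1}-t_i$ add up to at least $c/2$. Factor $w=u_1\cdots u_L$ into these $W_i$ and the remaining single letters.

Let $h$ send each index to its factor. Let $h'$ do the same, except that it replaces each $W_i$ by $W_i'$. Let $\ell$ be the counter on $[L]^*$ that gives the index of $W_i$ the value $t_{i+1}-t_i$, and the other indices the value $0$.

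Apply $H(n,k)$ to the word $1\,2\cdots L$ and the system $\mathcal S_1h$ extended by $\ell$. We get a word $y$ of bounded size with $\ell(y)\ge c/2$. By Lemmas 3.3 and 4.5, the word $v=h'(y)$ has bounded size and imitates $w$ for $\mathcal S_1$ with a bounded constant. Finally, superadditivity gives
$$c(v)\ge\ell(y)/C_1\ge c/(2C_1).\qquad∎$$

### A.4 Removing a network with terminals

Let $n$ be $3d+1$ or $3d+2$ with $d\ge1$, and assume $H(n,k)$. Let $\mu$ have level $n$.

The entries of $\mu$ between inner states form a plain network of lower level, which we can add to the rest of the system. The other non-constant entries have the form $(\mathsf{in},q)$, $(p,\mathsf{out})$ or $(\mathsf{in},\mathsf{out})$, with $p,q$ inner. Call them *terminal entries*. It suffices to prove the following claim.

**Claim.** *Let $\mathcal S$ be covered by $H(n,k)$, let $\mu$ have level $n$, and let $X$ be a set of terminal entries. For a bounded $C$, every word $w$ is $C$-imitated for $\mathcal S$ by a word $v$ of bounded size such that $\mu(v)[e]\ge\mu(w)[e]/C$ for all $e\in X$.*

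We argue by induction on $|X|$. The case $X=\varnothing$ is $H(n,k)$. An entry of value $0$ can be dropped from $X$. So can an entry of value $\infty$, after adding the support of $\mu$ to $\mathcal S$. We may thus assume that all entries in $X$ have finite positive values on $w$. Let $e=(p_0,q_0)\in X$ have the *largest* value $N$.

**The potential.** Let $\mu_e$ be $\mu$ with any terminal that does not occur in $e$ deleted. Put $D_j(q)=\mu_e(a_1\cdots a_j)[p_0,q]$, except that $D_K(q)=0$ for $q\ne q_0$. This is a potential for $\mu_e$. Consider the band $(N/3,2N/3)$.

The terminals of $\mu_e$ are never middle. Indeed, if $p_0=\mathsf{in}$ then $D_j(\mathsf{in})=0$ for all $j$, and if $q_0=\mathsf{out}$ then $D_j(\mathsf{out})\ge N$ for all $j$. Moreover, times $0$ and $K$ are not full, $p_0$ is low at time $0$, and $q_0$ is high at time $K$.

Cut $w$ at all the times that are not full, obtaining $w=u_1\cdots u_L$. Each $u_i$ is either a letter or a word $azb$, where $a,b$ are letters and every letter of $z$ lies between two full times.

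**Inside a factor.** Let $x=\mathsf{in}$ if $p_0=\mathsf{in}$, and let $x=\mathsf{out}$ otherwise, in which case $q_0=\mathsf{out}$. On any letter $a_j$ of $z$, every transition between $x$ and an inner state costs more than $N/3$. In the two cases, the potential inequality gives respectively
$$\mu(a_j)[\mathsf{in},q]\ge D_j(q)>N/3,\qquad \mu(a_j)[p,\mathsf{out}]\ge N-D_{j-1}(p)>N/3.$$

Let $\mu^-$ be $\mu$ with $x$ deleted. Its level is below $n$. By $H(n,k)$, some word $z'$ of bounded size $C_1$-imitates $z$ for $\mathcal S$ extended by $\mu^-$, where $C_1\ge1$ is bounded. Then
$$\mu(z')\ge\frac{\mu(z)\wedge N}{3C_1}.\tag{1}$$
For entries not involving $x$, this is condition 4 for $\mu^-$. For a non-constant entry involving $x$, recall that $z'$ uses only letters of $z$. A path of finite cost for this entry falls into one of two cases:

- it uses a transition between $x$ and an inner state, and costs more than $N/3$;
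- it passes directly from $\mathsf{in}$ to $\mathsf{out}$ on some letter of $z$, and costs at least $\mu(z)[\mathsf{in},\mathsf{out}]$.

This proves (1).

Put $u_i'=az'b$, or $u_i'=u_i$ if $u_i$ is a letter. Let $h(i)=u_i$ and $h'(i)=u_i'$. For non-negative numbers we have $\sum_i(x_i\wedge N)\ge(\sum_ix_i)\wedge N$. Applying this along each path, (1) extends to every $y\in[L]^*$:
$$\mu(h'(y))\ge\frac{\mu(h(y))\wedge N}{3C_1}.\tag{2}$$

**Between factors.** The restriction of $D$ to the cut times is a potential for $\mu_eh$ on $1\,2\cdots L$. At each of these times, at most $d-1$ states are middle. Lemma 4.6 provides $\kappa$ and a network $\nu$ of width $d-1$, hence of level below $n$.

Apply the induction hypothesis of the Claim to the system $\mathcal Sh$ extended by $\kappa$ and $\nu$, the network $\mu h$, and the set $X\setminus\{e\}$. We obtain a word $y$ of bounded size and a bounded constant $C_2$. Lemma 4.6 takes care of the entry $e$, so
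$$\mu(h(y))[e']\ge\mu(w)[e']/(3C_2)\qquad\text{for all } e'\in X.$$

Let $v=h'(y)$. By Lemmas 3.3 and 4.5, it has bounded size and $C_1C_2$-imitates $w$ for $\mathcal S$. Every entry in $X$ has value at most $N$ on $w$, so (2) gives $\mu(v)[e']\ge\mu(w)[e']/(9C_1C_2)$ for all $e'\in X$. This proves the Claim and completes the proof of Theorem 4.4. ∎

### A.5 Upper bounds for max-plus matrices

**Proposition A.1.** *Let $M$ be a morphism to $d\times d$ max-plus matrices with entries in $\mathbb R_{\ge0}\cup\{-\infty\}$. In Theorem 4.4 one may also require that $M(v)$ has the same support as $M(w)$ and that $M(v)\le C\,M(w)$. The bounds $s$ and $C$ then also depend, computably, on $d$.*

*Proof.* Apply Theorem 2.5 to the support of $M$, and argue by induction on the height of the tree. Letters and binary nodes are immediate. Consider a node $w=u_1\cdots u_L$ with $L\ge3$, whose children all have the same idempotent support $E$. We view $E$ as a relation, so that $E^j=E$ for all $j\ge1$. Let $u_i'$ be the word given by induction for $u_i$, and let $h(i)=u_i$ and $h'(i)=u_i'$.

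For each $(r,r')\in E$, extend $\mathcal Sh$ by the counter $\ell_{rr'}(i)=M(u_i)[r,r']$. By Theorem 4.4, some $y$ of bounded size $C$-imitates $2\cdots(L-1)$ for this system. We take $v=h'(1\,y\,L)$. Its size, its support and the imitation property follow from Lemmas 3.3 and 4.5.

By the induction hypothesis, $M(v)$ is at most a bounded multiple of $M(h(1\,y\,L))$. It remains to bound the latter. Fix $(p,q)\in E$ and let $N=M(w)[p,q]$. Take a path of finite weight for $Mh$ from $p$ to $q$ on $1\,y\,L$.

Each step of this path weighs at most $N$. Indeed, since $E^j=E$, a step taken on the letter $i$ extends to a path from $p$ to $q$ on $1\,2\cdots L$ that takes the same step on $i$. Here we use that $y$ contains neither $1$ nor $L$.

Now consider the steps $(r,r')$ taken on letters of $y$.

- If $(r',r)\notin E$, the path never returns to $r$, by transitivity of $E$. There are at most $d$ such steps.
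- If $(r',r)\in E$, some path from $p$ to $q$ on $1\,2\cdots L$ takes the step $(r,r')$ on every even letter between $2$ and $L-1$. Another takes it on every odd letter in this range. Hence $\ell_{rr'}(2\cdots(L-1))\le2N$, and so $\ell_{rr'}(y)\le2CN$.

The total weight is therefore at most $(2+d+2Cd^2)N$. ∎

### A.6 Proof of Theorem 4.1

Given $w$, regard its positions as distinct letters. Let $\mu$ and $M$ be the min-plus and max-plus morphisms of the automaton. Form a system containing the plain network $\mu$.

For each pair $(p,q)$ connected by a run on $w$, fix a lightest and a heaviest such run. For each of these runs, add two objects to the system:

- the counter that records its weight at each position;
- the gluing morphism that colours each time by the state of the run.

Apply Proposition A.1 to get $v$. The words $v$ and $w$ connect the same pairs of states, and we have $\min_v\ge\min_w/C$ and $\max_v\le C\max_w$.

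The gluing morphisms ensure that each chosen run, rearranged along $v$, is again a run with the same endpoints. The counters then give $\min_v\le C\min_w$ and $\max_v\ge\max_w$. ∎

## B Proofs for §5 (asymptotic growth)

### B.1 Powers of a matrix

Let $\operatorname{opt}$ be either $\min$ or $\max$.

**Lemma B.1.** *Consider a directed graph with $d$ vertices and non-negative edge weights, vertices $p,q$, and an integer $n\ge4d^2$. Call $(\rho,\gamma)$ admissible if:*

- *$\rho$ is a walk from $p$ to $q$ of length at most $2d^2$;*
- *$\gamma$ is a simple cycle that meets $\rho$;*
- *$|\gamma|$ divides $n-|\rho|$.*

*There is a walk of length $n$ from $p$ to $q$ if and only if there is an admissible pair. The optimal weight of such a walk is then within a factor $2d$ of*
$$\operatorname*{opt}_{(\rho,\gamma)\text{ admissible}}\big(\mathrm{wt}(\rho)+n\,\mathrm{wt}(\gamma)\big).$$

*Proof.* An admissible pair gives a walk of length $n$ and weight $\mathrm{wt}(\rho)+k\,\mathrm{wt}(\gamma)$, where $k=(n-|\rho|)/|\gamma|$ lies between $n/(2d)$ and $n$. It suffices to show that some optimal walk has this form.

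Split an optimal walk by Lemma 2.4. At least one cycle is removed, since $n>d^2$. Let $\gamma$ be a removed cycle of optimal mean weight. Among any $|\gamma|$ cycles, some nonempty subfamily has total length divisible by $|\gamma|$, by the pigeonhole principle on partial sums. Replacing that subfamily by copies of $\gamma$ keeps the length and does not worsen the weight.

Repeat this until fewer than $|\gamma|$ of the original cycles remain. Inserting these into the skeleton gives a walk $\rho$ of length at most $2d^2$. It meets $\gamma$, because the skeleton visits every vertex of the original walk. ∎

### B.2 Proof of Theorem 5.1

Take the disjoint union of the given automata, and let $d$ be its number of states. By Theorem 4.1, the profile is at finite Hausdorff distance from its restriction to the instances of a computable finite set of patterns.

Split each pattern into finitely many *cases*. In a case, every variable either has a fixed value below $4d^2$, or is *large*: it is at least $4d^2$ and has a fixed residue modulo $d!$. Let $x_1,\dots,x_r$ be the large variables. Call a function *piecewise linear* if it is built from $0$ and the coordinates by $+$, $\min$ and $\max$. Such functions are Lipschitz and positively homogeneous.

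Fix a case, a subpattern, and an entry of its min-plus or max-plus matrix. We claim that one of the following holds for all instances, and that we can compute which:

1. there is no run;
2. the entry is $0$;
3. the entry is within a constant factor of $\exp F(\log x_1,\dots,\log x_r)$, for a computable piecewise linear $F$.

The proof is by induction on the subpattern. Letters are immediate. For concatenations and fixed powers, each entry is a minimum or maximum of finite sums, and a finite sum is within a constant factor of its largest term. For a large power, apply Lemma B.1 to the matrix of the subpattern being raised. The admissible pairs depend only on the support of this matrix and on the residue of the exponent. Multiplication by $x_i$ adds $\log x_i$ to the logarithm. This proves the claim.

In a given case, either all instances lie in $\mathcal D$ or none does. Keep the cases of the first kind. Since $1+f$ is within a factor $2$ of $\max(1,f)$, each of them has a computable map $F:\mathbb R_{\ge0}^r\to\mathbb R_{\ge0}^k$ with piecewise linear coordinates such that
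$$\lambda(\text{instance})=F(\log x_1,\dots,\log x_r)+O(1).$$

The allowed vectors $(\log x_i)_i$ form a set at finite Hausdorff distance from $\mathbb R_{\ge0}^r$. The profile of the case is therefore at finite Hausdorff distance from $F(\mathbb R_{\ge0}^r)$. Resolving the minima and maxima in $F$ divides $\mathbb R_{\ge0}^r$ into finitely many rational cones, on each of which $F$ is linear with integer coefficients. Their images are computable rational cones. Let $\mathcal K$ be the union of these images over all the cases kept.

Finally, a rational point $y\in\mathcal K$ equals $F(\xi)$ for some case and some rational $\xi\ge0$, because a feasible rational linear system has a rational solution. Choose $m\ge1$ such that $m\xi$ is integral. Set $x_i=c_i+d!\,n^{m\xi_i}$, where $c_i\ge4d^2$ has the prescribed residue. The resulting sequence $(w_n)$ is cfp by Proposition 3.4, and $\lambda(w_n)=my\log n+O(1)$. ∎

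### B.3 Proofs of Theorem 5.2 and Corollary 5.4

*Proof of Theorem 5.2.* Apply Theorem 5.1 to $(g,f)$, with coordinates $(x,y)$. Let $B$ bound the Hausdorff distance in the maximum norm.

Suppose that some generator of a cone of $\mathcal K$ has the form $(0,y)$ with $y>0$. Then the whole vertical ray lies in $\mathcal K$. So $f$ is unbounded on a set of words where $g$ is bounded, and $R(n)=\infty$ for all large $n$.

Otherwise, let $\alpha$ be the largest slope $y/x$ of a nonzero generator, or $0$ if there is none. Then $y\le\alpha x$ on $\mathcal K$, which gives $1+f=O((1+g)^\alpha)$ and $R(n)=O(n^\alpha)$. If $\alpha=0$, the matching lower bound holds because $\mathcal D$ is nonempty.

If $\alpha>0$, then $(t,\alpha t)\in\mathcal K$ for all $t\ge0$. For large $n$, take $t=\log(1+n)-B$. This gives a word with $g(w)\le n$ and $\log(1+f(w))\ge\alpha t-B$, so $R(n)=\Omega(n^\alpha)$. The cfp sequence is the one associated with $(1,\alpha)\in\mathcal K$. ∎

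*Proof of Corollary 5.4.* In $U$, replace $+$ by $\max$, $\times$ by $+$, and $1+f_i$ by the $i$-th coordinate. This gives a piecewise linear $\widehat U$ with $\log U(w)=\widehat U(\lambda(w))+O(1)$. Define $\widehat V$ in the same way.

By Theorem 5.1 and the Lipschitz property, $U=O(V)$ holds exactly when $\widehat U-\widehat V$ is bounded above on $\mathcal K$. By homogeneity, this means that $\widehat U\le\widehat V$ on $\mathcal K$. That is a sentence of linear real arithmetic, hence decidable. ∎

## C Proof of Theorem 6.1

Say that a total min-plus function $f$ has *index* $\gamma\ge1$ if the shortest word with $f(u)\ge N$ has length $\Theta(N^\gamma)$. Writing $\beta=1/\gamma$, this is equivalent to $G_f(n)=\Theta(n^\beta)$. In particular, $f(u)\le C|u|^\beta$ for some constant $C$ and all $u$.

Let $f$ have index $\gamma$. Take a fresh letter $\#$, and for $w=u_1\#\cdots\#u_k$ define
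$$f'(w)=\min\big(k-1,f(u_1),\dots,f(u_k)\big),\qquad f''(w)=\min\Big(|u_1|,\dots,|u_k|,\ \sum_if(u_i)\Big).$$
Both are total min-plus functions. An automaton can guess one block and ignore the others, it can restart at each $\#$, and a minimum is computed by a disjoint union.

**The index of $f'$ is $\gamma+1$.** If $f'(w)\ge N$, then $w$ has more than $N$ blocks, each of length $\Omega(N^\gamma)$. Conversely, take $N+1$ copies of a shortest $u$ with $f(u)\ge N$. This gives a word of length $O(N^{\gamma+1})$ and value at least $N$.

**The index of $f''$ is $2-\beta$.** If $f''(w)\ge N\ge1$, then every block has length at least $N$. Since $\beta\le1$,
$$N\le C\sum_i|u_i|^\beta\le CN^{\beta-1}|w|,$$
so $|w|=\Omega(N^{2-\beta})$.

Conversely, let $m=\lceil CN^\beta\rceil$, and let $u$ be a shortest word with $f(u)\ge m$. Then $N\le|u|=O(N)$. Taking $\lceil N/m\rceil$ copies of $u$ gives a word of length $O(N^{2-\beta})$ and value at least $N$.

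**Reaching every rational.** The length function has index $1$. In terms of $\delta=\gamma-1$, the two constructions act by $\delta\mapsto\delta+1$ and $\delta\mapsto\delta/(1+\delta)$.

A positive fraction $a/b$ is the image of $(a-b)/b$ under the first map if $a\ge b$. It is the image of $a/(b-a)$ under the second map if $a<b$. By induction on $a+b$, every rational $\delta\ge0$ is reached from $0$. Hence every rational $\gamma\ge1$ is an index, and every rational $\alpha=1/\gamma$ in $(0,1]$ is a growth exponent.

Example 2.2 is $f'$ for the length function, so it has index $2$. Example 2.3 applies the second construction to it, and has index $3/2$. ∎
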